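\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\jo}{\langle\omega\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Ground states of the Peierls chain]{Periodic and quasi-periodic ground states of the Peierls chain away from half-filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study electrons on a ring coupled to a classical lattice distortion, as described by the static Holstein and Su--Schrieffer--Heeger models. Peierls predicted that at filling $\rho$ the ground state is modulated with wave number $2\pi\rho$ and has a gap at the Fermi level. For global energy minimizers, this is a theorem when $\rho=1/2$. We prove it at weak coupling for all other fillings. If $\rho=p/q$ in lowest terms, every minimizer on a long ring has minimal period $q$, and the admissible range of couplings does not depend on $q$. If $\rho$ is irrational, every thermodynamic limit of minimizers is quasi-periodic. We also find the asymptotics of the gap, including the prefactor. The proof reduces the inhomogeneous gap equation to a universal problem, solves that problem, and deduces that a minimizer cannot cross its own translates.
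\end{abstract}

\maketitle

\section{Introduction}
In the 1950s, Peierls \cite{P1955} and Fr\"ohlich \cite{F1954} argued that a one-dimensional metal is unstable at zero temperature. If a fraction $\rho$ of the band is filled, a distortion of the lattice with wave number $2\pi\rho$ opens a gap at the Fermi level, and at small amplitude the gain in electronic energy exceeds the elastic cost. This argument shows that the undistorted chain is not the ground state. It does not identify the ground state, since it ignores competitors with longer periods, with defects, or with regions of different densities.

For $\rho=1/2$, Kennedy and Lieb \cite{KL1987} excluded all such competitors and proved that the ground state is dimerized. Their proof uses particle-hole symmetry, and to our knowledge the corresponding problem has remained open at the other fillings. In this paper, we solve it in the weak coupling regime.

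\subsection{The Peierls chain}
Let $K$ be the hopping operator $(Ku)_x=-u_{x+1}-u_{x-1}$ on the ring $\Z/L\Z$. A distortion is a vector $\phi\in\R^L$. It acts on the electrons through $V(\phi)=\sum_x\phi_xV_x$, where
$$
V_x=\begin{cases}|x\rangle\langle x| &\text{in the Holstein model},\\
-|x\rangle\langle x+1|-|x+1\rangle\langle x| &\text{in the Su--Schrieffer--Heeger (SSH) model}.\end{cases}
$$
We treat the two models together. If $e_1(\phi)\le\dots\le e_L(\phi)$ are the eigenvalues of $K+V(\phi)$, the energy of the chain with $N$ occupied levels is
\begin{equation}\label{EN}
E_N(\phi)=\frac1{2\lambda}\sum_{x}\phi_x^2+\sum_{j=1}^Ne_j(\phi).
\end{equation}
Here $\lambda>0$ is the coupling parameter, and $\rho=N/L$ is the filling. Including spin amounts to doubling $\lambda$. A \emph{ground state} is a global minimizer of $E_N$ on $\R^L$. Ground states exist because $E_N$ is continuous and coercive.

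\subsection{Density of states and the gap scale}
At Fermi momentum $k\in(0,\pi)$, the Fermi velocity of $K$ is $v=2\sin k$ and the density of states is $1/(\pi v)$. Since this density is finite and nonzero, the gap is expected to be exponentially small in $1/\lambda$. The correct scale turns out to be
\begin{equation}\label{Deltadef}
\Delta(\lambda,k):=8\sin k\,|\tan k|\times
\begin{cases}e^{-4\pi\sin k/\lambda}&\text{(Holstein)},\\
e^{-4\sin^2k}\,e^{-\pi\sin k/\lambda}&\text{(SSH)},\end{cases}
\end{equation}
for $k\neq\pi/2$. The associated coherence length is $v/\Delta$.

\subsection{Brief description of main results}
We prove three theorems.
\begin{itemize}
\item[$-$] Theorem \ref{periodth} shows that at filling $p/q$ every ground state has minimal period $q$. It also shows that the ground state energy is strictly convex in $N$.
\item[$-$] Theorem \ref{gapth} gives the small $\lambda$ behavior of the gap and of the distortion.
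\item[$-$] Theorem \ref{irrationalth} shows that the thermodynamic limit at an irrational filling is quasi-periodic and gapped.
\end{itemize}

\subsection{Universality}
Our starting point is the method used by Langmann and Lenells \cite{LL2024} for the antiferromagnetic mean-field equation of the Hubbard model. They subtract a reference equation from the gap equation, which eliminates the coupling parameter, and then measure energies in units of the exponentially small scale. If the density of states is regular at the Fermi level, the band structure drops out. At zero temperature, and with the solution normalized to be $r=1$, the equation that remains is
\begin{equation}\label{scalar}
\int_0^\infty\bigg(\frac1{\sqrt{1+\omega^2}}-\frac1{\sqrt{r^2+\omega^2}}\bigg)d\omega=0.
\end{equation}

In \cite{LL2024} the order parameter is a number. We perform the subtraction for an order parameter which is an arbitrary function of position. The number $r$ is then replaced by a function $\psi:\R\to\C$, and \eqref{scalar} by a variational problem for a Dirac operator. This problem is the same for both models and for all $\rho\ne1/2$. We prove that its only minimizers are the constants of modulus one. Hence a ground state is close to a cosine on every interval of the size of the coherence length.

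This does not yet give periodicity. The phase of the cosine could drift over longer distances, and the energy that locks it to the lattice is expected to be of order $\Delta^q$, far below our error terms. We never compute this energy. Instead, we subtract a second time: we take the difference of the gap equations for \emph{two} ground states and rescale it by its own size, however small. The limit is again universal. It shows that if the phases of two ground states agreed in two separate places, then exchanging the arcs between these places would lower the total energy. Periodicity follows by comparing a ground state with its translates.

\subsection{Related work}
At half-filling, the result of \cite{KL1987} was extended to interacting electrons in \cite{LN1995} and to positive temperature in \cite{GKS2023}, and the static Holstein model was treated in \cite{LM1994}.

The result closest to ours is due to Benfatto, Gentile, and Mastropietro \cite{BGM1998}. For the weakly coupled Holstein model at filling $p/q$, they constructed stationary points which are local minima within the class of $q$-periodic distortions. See \cite{M2002} for related work on incommensurate stationary points. Our theorems concern global minimizers among all distortions.

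Quasi-periodic ground states were found numerically in \cite{LA1983}, and exactly in \cite{BDK1982} for chains whose elastic energy is chosen to make the problem integrable. At strong coupling, the Holstein model has chaotic local minimizers \cite{AAR1992}.

Several ingredients of our proof have a history. The Dirac functional is known in physics as the mean-field energy of the chiral Gross--Neveu model \cite{GN1974}, and its amplitude and phase modes go back to \cite{LRA1974}. Concavity of the square root was used in \cite{KL1987}. The passage from non-crossing to periodicity is the argument of Aubry and Le Daeron \cite{AL1983} for the Frenkel--Kontorova model. In that model, non-crossing comes from a sign condition on the mixed second derivatives of the energy. For \eqref{EN} these derivatives oscillate in sign and have long range, and the needed sign appears only for the phase mode of the universal limit.

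\subsection{Organization of the paper}
Section \ref{mainsec} states the theorems. In Section \ref{gapsec}, we carry out the subtraction and obtain a priori bounds. The universal problem is solved in Section \ref{diracsec} and applied to the chain in Section \ref{localsec}. In Section \ref{ordersec}, we compare two minimizers and prove the theorems.

\subsection{Notation}
The letters $C$ and $c$ denote positive constants whose values may change. Functions on the ring are identified with $L$-periodic functions on $\Z$, and $d(x,y)$ is the distance on the ring. We write $\hat f(q)=\sum_xf(x)e^{-iqx}$, $\jo=\sqrt{1+\omega^2}$, and $\tilde\omega=\min(\omega,1)$. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$, and
$$[\beta]=\begin{pmatrix}0&\beta\\ \bar\beta&0\end{pmatrix}\qquad\text{for }\beta\in\C.$$

\section{Main results}\label{mainsec}
In this section, $I$ is a compact subset of $(0,1)\setminus\{1/2\}$ and $\Delta=\Delta(\lambda,\pi\rho)$. All statements hold for both models.

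\subsection{The period of the ground state}

\begin{theorem}[Peierls instability away from half-filling]\label{periodth}
There is a $\lambda_0=\lambda_0(I)>0$ with the following property. Suppose that $0<\lambda\le\lambda_0$, $\rho=N/L\in I$, and $L\Delta\ge1/\lambda_0$. Write $\rho=p/q$ in lowest terms. Then:
\begin{itemize}
\item[$(a)$] Every ground state $\phi$ has minimal period $q$.
\item[$(b)$] Every ground state has the form $\phi_x=f(\rho x)$, where $f:\R/\Z\to\R$ has total variation at most $13\Delta$.
\item[$(c)$] $\min E_{N-1}+\min E_{N+1}>2\min E_N$.
\end{itemize}
\end{theorem}
\begin{proof}See Section \ref{periodproof}.\end{proof}

Neither $\lambda_0$ nor the bound in $(b)$ depends on $q$. In particular, $(b)$ restricts the ground state even if $N$ and $L$ are coprime.

\subsection{The small $\lambda$ behavior of the gap and the distortion}

\begin{theorem}[Gap and local shape]\label{gapth}
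As $\lambda\downarrow0$ and $L\Delta\to\infty$, uniformly for $\rho=N/L\in I$ and for all ground states $\phi$,
$$e_{N+1}(\phi)-e_N(\phi)=2\Delta\,(1+o(1)).$$
Moreover, for each fixed $S>0$,
$$\max_{y}\ \min_{\vartheta\in\R}\ \max_{|x-y|\le S/\Delta}\big|\phi_x-\bar\phi-A\cos(2\pi\rho x+\vartheta)\big|=o(\Delta),$$
where $(\bar\phi,A)=(-\lambda\rho,2\Delta)$ for the Holstein model and $(\bar\phi,A)=(\frac{2\lambda}{\pi}\sin\pi\rho,\Delta)$ for the SSH model.
\end{theorem}
\begin{proof}See Section \ref{gapproof}.\end{proof}

\subsection{Irrational fillings}
We decrease $\lambda_0$, if necessary, so that $e_{N+1}-e_N\ge\Delta$ under the assumptions of Theorem \ref{periodth}.

\begin{theorem}[Incommensurate ground states]\label{irrationalth}
Fix $\lambda\in(0,\lambda_0]$. Consider ground states with $L\to\infty$ and $N/L\in I$, where $N/L$ tends to an irrational number $\rho$. Let $\phi:\Z\to\R$ be a pointwise limit point of these ground states. Then $\phi$ is not periodic, and
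$$\phi_x=f(\rho x)\qquad\text{for all }x\in\Z,$$
where $f:\R/\Z\to\R$ has total variation at most $13\Delta$. Along a subsequence, the intervals $(e_N,e_{N+1})$ converge to an open interval of length at least $\Delta$ which contains no spectrum of $K+V(\phi)$ on $\ell^2(\Z)$.
\end{theorem}
\begin{proof}See Section \ref{irrationalproof}.\end{proof}

\begin{remark}\upshape
Limit points exist, since ground states satisfy $\|\phi\|_\infty\le C\lambda$ by \eqref{gapeq} below. We make no claim about strong coupling, about the continuity of $f$, or about uniformity as $\rho$ tends to $0$, $1/2$, or $1$.
\end{remark}

\section{The gap equation}\label{gapsec}

\subsection{The grand canonical problem}
We first fix the chemical potential $\mu$ instead of $N$. We parametrize it by $k\in(0,\pi)\setminus\{\pi/2\}$ and use the following quantities:
$$
\begin{array}{l|ccccc}
 & c_k & t & \mu & g & \varsigma\\ \hline
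\text{Holstein} & k/\pi & 1 & -\lambda c_k-2\cos k & 1 & 0\\
\text{SSH} & -(2/\pi)\sin k & 1-\lambda c_k & -2t\cos k & -2e^{-ik} & 2\sin^2k
\end{array}
$$
Here $c_k$ is the expectation of $V_x$ in the free Fermi sea on $\Z$. With $\lambda'=\lambda/t$ and $\nu=|g|^2/(2\pi v)$, definition \eqref{Deltadef} reads
\begin{equation}\label{Delta2}
\Delta=\Delta(\lambda,k)=8\sin k\,|\tan k|\,e^{-\varsigma-1/(\nu\lambda')}.
\end{equation}
Substitute $\phi=-\lambda c_k+t\varphi$. Then $K+V(\phi)-\mu=tH_\varphi$, where $H_\varphi=K+2\cos k+V(\varphi)$. Up to an additive constant, $\min_N(E_N(\phi)-\mu N)$ equals $t\,\Omega(\varphi)$, where
$$\Omega(\varphi)=\frac1{2\lambda'}\sum_x\varphi_x^2-c_k\sum_x\varphi_x+\tr\min(H_\varphi,0).$$
From now on, a \emph{minimizer} means a global minimizer of $\Omega$.

We argue by compactness. Unless otherwise stated, the parameters run through a sequence with
\begin{equation}\label{sequence}
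\lambda\to0,\qquad k\to k_\infty\in(0,\pi)\setminus\{\pi/2\},\qquad L\Delta\to\infty .
\end{equation}
We suppress the index, and assertions refer to all sufficiently late terms. Since the sequence is arbitrary, all conclusions are uniform in the choice of minimizers and of base points.

Let $G_\omega=(H_\varphi-i\omega)^{-1}$ on the ring. Let $G_\omega^0$ be the same operator for $\varphi=0$, and let $G_\omega^\Z$ be its analogue on $\Z$:
\begin{equation}\label{Gfree}
G^\Z_\omega(x,y)=\frac{ie^{ip|x-y|}}{2\sin p},\qquad 2\cos k-2\cos p=i\omega,\qquad \im p\ge c\ln(1+\omega).
\end{equation}
If $P=\frac12(1-\sgn H_\varphi)$, then $\tr\min(H_{\varphi'},0)\le\tr H_{\varphi'}P$ for every $\varphi'$, with equality at $\varphi'=\varphi$. Since $\sgn H_\varphi=\frac2\pi\int_0^\infty\re G_\omega\,d\omega$, every minimizer solves the gap equation
\begin{equation}\label{gapeq}
\frac{\varphi_x}{\lambda'}=c_k-\tr V_xP=\frac1\pi\int_0^\infty\re\big(\tr V_xG_\omega-\tr V_xG^\Z_\omega\big)\,d\omega .
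\end{equation}
In particular, $\|\varphi\|_\infty\le C\lambda$.

\subsection{Estimates for the Green function}

\begin{lemma}\label{Glemma}
There is a $C_0$ such that the following holds if $\|\varphi\|_\infty\le M$ and $\max(C_0M,\Delta)\le\Lambda\le1$.

$(a)$ For $\omega\ge\Lambda$ and $j=0,1,2$, the remainder after $j$ terms of the Neumann series $G_\omega=G^0_\omega-G^0_\omega V(\varphi)G^0_\omega+\cdots$ has a kernel bounded by
$$C(M/\omega)^j(1+\omega)^{-1}e^{-c\tilde\omega d(x,y)}.$$

$(b)$ $|\int_0^\Lambda\re G_\omega(x,y)\,d\omega|\le C\Lambda$, and likewise for $G^\Z_\omega$.

$(c)$ If $\Lambda=O(\Delta)$, $0\le\omega\le\Lambda$, and $\|G_\omega\|=O(1/\Delta)$, then $|G_\omega(x,y)|\le Ce^{-c\Delta d(x,y)}$.
\end{lemma}
\begin{proof}
The kernel of $G^0_\omega$ is the periodization of \eqref{Gfree}. It obeys the bound in $(a)$ with $j=0$. For small $c$, its row sums with weight $e^{c\tilde\omega d(x,y)}$ are at most $C/\omega$. This proves $(a)$.

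For real $e$,
$$\bigg|\int_0^\Lambda\frac{e\,d\omega}{e^2+\omega^2}-\frac{\Lambda e}{e^2+\Lambda^2}\bigg|\le\frac{C\Lambda^2}{e^2+\Lambda^2}.$$
By the spectral theorem, the integral in $(b)$ is therefore bounded by $C\Lambda\max_{x,y}|G_\Lambda(x,y)|\le C\Lambda$.

For $(c)$, write
$$G_\omega=G_\Lambda+i(\omega-\Lambda)G_\Lambda^2-(\omega-\Lambda)^2G_\Lambda G_\omega G_\Lambda$$
and conjugate with $e^{c\Delta d(\cdot,y)}$, as in \cite{CT1973}. This changes $H_\varphi$ by $O(c\Delta)$ in norm, so for small $c$ the conjugated $G_\omega$ has norm $O(1/\Delta)$. By $(a)$, the rows and columns of the conjugated $G_\Lambda$ have $\ell^2$ norm $O(\Delta^{-1/2})$. Hence all three terms have bounded entries.
\end{proof}

We will repeatedly replace $G^0_\omega$ by $G^\Z_\omega$ for $\omega\ge\Delta$. By \eqref{Gfree}, $\tr V_xG^0_\omega$ differs from $\tr V_xG_\omega^\Z$ by $O((1+\omega)^{-2}e^{-c\tilde\omega L})$. The same bound holds for the difference between $\tr V_xG^0_\omega V_yG^0_\omega$ and the periodization in $y$ of $\tr V_xG^\Z_\omega V_yG^\Z_\omega$. After integration over $\omega\ge\Delta$, these \emph{finite-size errors} are
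\begin{equation}\label{finitesize}
O(L^{-1}e^{-c\Delta L}).
\end{equation}

\subsection{Subtraction of the logarithm}
For $0\le\Lambda\le1$, define on $\Z$
$$\chi_\Lambda(x)=-\frac1\pi\int_\Lambda^\infty\re\tr\big(V_0G^\Z_\omega V_xG^\Z_\omega\big)d\omega,
\qquad \mathcal L_\Lambda w=\frac{w}{\lambda'}-\chi_\Lambda*w .$$
Put $\kappa=2\Lambda/v$, $m(x)=e^{-\kappa|x|}/(2|x|)$ for $x\ne0$, $m(0)=0$, and $m_\pm(x)=e^{\pm2ikx}m(x)$. The next lemma supplies the reference equation that eliminates $\lambda$.

\begin{lemma}\label{chilemma}
We have $\chi_\Lambda=\nu(m_++m_-)+r_\Lambda$ with $|r_\Lambda(x)|\le C(1+x^2)^{-1}e^{-c\Lambda|x|}$. Moreover,
\begin{equation}\label{reference}
\frac1{\lambda'}-\hat\chi_\Lambda(2k)=\nu\ln\frac{2\Lambda}{\Delta}+o(1)\qquad\text{as }\Lambda\downarrow0 .
\end{equation}
\end{lemma}
\begin{proof}
Clearly $|\chi_\Lambda(0)|\le C$. For $x\ne0$, \eqref{Gfree} gives, in both models,
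$$-\tr V_0G^\Z_\omega V_xG^\Z_\omega=\frac{|g|^2e^{2ip|x|}}{4\sin^2p}=-\frac{|g|^2}{4|x|\sin p}\,\frac{\partial}{\partial\omega}e^{2ip|x|}.$$
Integrate by parts, and use $|\partial_\omega(1/\sin p)|\le C(1+\omega)^{-2}$ and $p(\Lambda)=k+i\Lambda/v+O(\Lambda^2)$. This proves the first assertion. By dominated convergence, $r_\Lambda\to r_0$ in $\ell^1$ as $\Lambda\downarrow0$, locally uniformly in $k$.

For $0<q<2\pi$, performing the $\omega$-integral in Fourier space gives the Lindhard function
$$\hat\chi_0(q)=\frac1{4\pi\sin(q/2)}\ \mathrm{p.v.}\!\int_{q/2-k}^{q/2+k}\frac{\gamma(u)}{\sin u}\,du,$$
where $\gamma=1$ (Holstein) or $\gamma=4\cos^2u$ (SSH). The primitives are $\ln|\tan\frac u2|$ and $4\ln|\tan\frac u2|+4\cos u$. Thus
$$\hat\chi_0(q)=\nu\Big(\ln\frac{4|\tan k|}{|q-2k|}-\varsigma\Big)+o(1)\qquad\text{as }q\to2k .$$
Since $\hat m(q)=-\ln|1-e^{-\kappa+iq}|$, the first assertion shows that $\hat\chi_\Lambda(2k)$ is given by the same formula with $|q-2k|$ replaced by $\kappa$. Together with \eqref{Delta2}, this is \eqref{reference}.
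\end{proof}

We now rescale. Let $s_x=\Delta x/v$. For $w:\Z\to\R$ and continuous $\beta:\R\to\C$, put
$$a[w]_x=\frac{w_{x+1}-e^{-2ik}w_x}{2i\sin2k},\qquad w^\flat_x=g\,e^{-2ikx}a[w]_x,\qquad
\beta^\sharp_x=2\re\big(g^{-1}\beta(s_x)e^{2ikx}\big).$$
Then $w=2\re a[w]$. We say that $w$ has \emph{profile} $\beta$ if $w^\flat_x-\beta(s_x)\to0$ uniformly for bounded $s_x$. Equivalently, $w_x-\beta^\sharp_x\to0$ uniformly for bounded $s_x$.

Let $\mathcal C$ be the class of bounded functions $\psi:\R\to\C$ such that, for some $C$,
$$|\psi(s)-\psi(s')|\le C/\ln(2+|s-s'|^{-1}).$$
Let $\mathsf M_R$ be the Fourier multiplier $\frac12\ln(4R^2+p^2)$ on $\R$.

\begin{lemma}\label{Llemma}
$(a)$ If $\Delta\le\Lambda=o(1)$ and $w$ is bounded, then
$$\|w\|_\infty\ln(2\Lambda/\Delta)\le C\big(\|\mathcal L_\Lambda w\|_\infty+\|w\|_\infty\big).$$

$(b)$ Fix $R\ge1$ and a sufficiently small $\epsilon\ge0$. If $|w_x|+|(\mathcal L_{R\Delta}w)_x|\le Ce^{\epsilon|s_x|}$, then $w$ has a profile along a subsequence. If $\epsilon=0$, the profile lies in $\mathcal C$.

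$(c)$ For fixed $R\ge1$ and $\zeta\in C_c^\infty(\R)$, the function $\mathcal L_{R\Delta}\zeta^\sharp$ is $O(e^{-c|s_x|})$ and has profile $\nu\mathsf M_R\zeta$.
\end{lemma}
\begin{proof}
Let
$$(\mathcal MF)_x=\ln(2\Lambda/\Delta)F_x+\sum_ym(y)(F_x-F_{x-y}).$$
By Lemma \ref{chilemma},
\begin{equation}\label{LM}
\nu e^{2ikx}\mathcal Me^{-2ikx}-\mathcal L_\Lambda=b+(\nu m_-+r_\Lambda)*{}
\end{equation}
for a constant $b$, and the symbol of this operator at $2k$ is $o(1)$. Since $4k_\infty\notin2\pi\Z$, the number $\hat m_-(2k)$ is bounded, and hence so is $b$. Moreover,
$$|a[m_-]_x|\le C|m(x+1)-m(x)|\le C(1+x^2)^{-1}e^{-c\Lambda|x|}.$$
Applying \eqref{LM} to $a[w]$, we therefore get
\begin{equation}\label{Mw}
\nu\mathcal Mw^\flat=(\mathcal L_\Lambda w)^\flat+e^{-2ikx}\,r'*w,\qquad |r'(x)|\le C(1+x^2)^{-1}e^{-c\Lambda|x|}.
\end{equation}
Write $\mathcal M=b'-\tilde m*{}$, where $\tilde m=m+\delta_0$. Then $\mathcal M^{-1}$ is convolution with $h=\sum_{j\ge0}(b')^{-j-1}\tilde m^{*j}\ge0$, and $\sum_xh(x)=1/\ln(2\Lambda/\Delta)$. This and \eqref{Mw} prove $(a)$.

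Now let $\Lambda=R\Delta$. We have
$$\sum_xm(x)\big(\cosh(\kappa x/2)-1\big)\to\tfrac12\ln\tfrac43<\ln2,$$
so $\sum_xh(x)e^{|s_x|}\le C$. Like $\tilde m$ and its convolution powers, $h$ is even and nonincreasing in $|x|$. Also, $0\le\hat h(q)\le C/\ln(2+|q|/\Delta)$ for $|q|\le\pi$. Let $F_{2j}\le 2j$ be the Fej\'er kernel, with coefficients $(1-|x|/2j)_+$. For $0<s_j\le1$,
$$\|h(\cdot+j)-h\|_1\le2\sum_{|x|\le j}h(x)\le4\int_{-\pi}^\pi F_{2j}(q)\hat h(q)\frac{dq}{2\pi}\le\frac{C}{\ln(2+1/s_j)};$$
in the last step we split the integral at $|q|=\Delta s_j^{-1/2}$. If the weight $e^{\epsilon|s_x|}$ with $\epsilon\le1/2$ is included in the norm, the Cauchy--Schwarz inequality gives the square root of this bound. The right-hand side of \eqref{Mw} is $O(e^{\epsilon|s_x|})$, so $(b)$ follows from the Arzel\`a--Ascoli theorem.

For $(c)$, apply \eqref{LM} to $\zeta(s_x)e^{2ikx}$. On this slowly modulated wave, the right-hand side acts as multiplication by its symbol at $2k$, up to an error $o(1)$; for $m_-$ this follows by summation by parts. Finally, $\mathcal M\zeta(s_x)$ is a Riemann sum for
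$$\ln(2R)\zeta(s)+\int_\R\frac{e^{-2R|s'|}}{2|s'|}\big(\zeta(s)-\zeta(s-s')\big)ds'=\mathsf M_R\zeta(s).$$
The decay follows from that of $\chi_{R\Delta}$.
\end{proof}

\begin{lemma}\label{apriorilemma}
Minimizers satisfy $\|\varphi\|_\infty\le C\Delta$. Along a subsequence, $\varphi/\Delta$ has a profile $\psi\in\mathcal C$.
\end{lemma}
\begin{proof}
Let $M=\|\varphi\|_\infty=O(\lambda)$ and $\max(C_0M,\Delta)\le\Lambda=o(1)$. Split the integral in \eqref{gapeq} at $\Lambda$. The lower part is $O(\Lambda)$ by Lemma \ref{Glemma}$(b)$. By Lemma \ref{Glemma}$(a)$ and \eqref{finitesize}, the upper part is $\chi_\Lambda*\varphi+O(M^2/\Lambda)+o(\Lambda)$. Hence $\mathcal L_\Lambda\varphi=O(\Lambda)$.

If $C_0M\ge\Delta$, we take $\Lambda=C_0M$, and Lemma \ref{Llemma}$(a)$ gives $\ln(2C_0M/\Delta)\le C$. Thus $M\le C\Delta$ in any case. We may now take $\Lambda=R\Delta$ with $R$ large and fixed, and apply Lemma \ref{Llemma}$(b)$.
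\end{proof}

\section{The universal problem}\label{diracsec}

\subsection{The Dirac operator}
For $\psi\in\mathcal C$, let $\mathcal D_\psi=-i\sigma_3\partial_s+[\psi]$. For $\omega>0$, the equation $\mathcal D_\psi y=i\omega y$ reads
\begin{equation}\label{ode}
y'=Xy,\qquad X=\begin{pmatrix}-\omega&-i\psi\\ i\bar\psi&\omega\end{pmatrix}.
\end{equation}
The matrix $X$ is Hermitian, with eigenvalues $\pm\sqrt{\omega^2+|\psi|^2}$.

Suppose that $|\psi|\le M$. The slope $u=y_1/y_2$ satisfies
\begin{equation}\label{riccati}
u'=-2\omega u-i\psi-i\bar\psi u^2,
\end{equation}
so $|u|'\le-2\omega|u|+M(1-|u|^2)$ for $|u|\le1$. Thus the disc $|u|\le u_M:=M/(\omega+\sqrt{\omega^2+M^2})$ is forward invariant. By compactness, there is a solution $y^-$ whose slope stays in this disc on all of $\R$. Since $(|y_2|^2-|y_1|^2)'=2\omega|y|^2$, it decays exponentially at $-\infty$ and grows exponentially at $+\infty$. Similarly, there is a solution $y^+$ with $|y_2^+/y_1^+|\le u_M$ that decays at $+\infty$ and grows at $-\infty$.

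These solutions are unique up to scalars. Their slopes therefore depend continuously on $\psi$ under bounded, locally uniform convergence. For any two vectors obeying the respective slope bounds,
\begin{equation}\label{Theta}
0\le\Theta(y^+,y^-):=-\ln\frac{|\det(y^+,y^-)|}{|y^+||y^-|}\le\ln\frac{1+u_M^2}{1-u_M^2}=\frac12\ln\Big(1+\frac{M^2}{\omega^2}\Big).
\end{equation}
The right-hand side is integrable over $\omega\in(0,\infty)$.

The Green function $\mathcal G_\omega(s,s')$ of $\mathcal D_\psi-i\omega$ is the unique bounded matrix solution of \eqref{ode} on $s\neq s'$ that jumps by $i\sigma_3$ at $s=s'$. For $\psi=1$,
\begin{equation}\label{Gconst}
\mathcal G_\omega(s,s')=\big(i\jo\sgn(s-s')\sigma_3+\sigma_1+i\omega\big)\frac{e^{-\jo|s-s'|}}{2\jo}.
\end{equation}

Let $\tilde\psi=\psi+\beta$, where $\beta\in\mathcal C$ is supported in $[a,b]$. Normalize the solutions for $\tilde\psi$ by $\tilde y^-=y^-$ on $s\le a$ and $\tilde y^+=y^+$ on $s\ge b$. Then
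\begin{equation}\label{Ddef}
D_\omega:=\ln\bigg|\frac{\det(\tilde y^+,\tilde y^-)}{\det(y^+,y^-)}\bigg|
=\int_0^1\!\!\int_\R\re\tr\big(\mathcal G_\omega^{\psi+\tau\beta}(s,s)[\beta(s)]\big)\,ds\,d\tau .
\end{equation}
Indeed, let $\Pi(s)$ be the projection onto $y^-(s)$ along $y^+(s)$. By variation of constants, the variation of $\ln\det(y^+,y^-)$ is $\int\tr(\Pi\,\delta X)ds$. Here $\delta X=-i\sigma_3[\beta]$, and $\mathcal G_\omega(s-0,s)=-i\Pi(s)\sigma_3$. The jump of $\mathcal G_\omega$ does not affect the trace in \eqref{Ddef}.

The universal energy difference is
\begin{equation}\label{Edef}
\mathcal E(\tilde\psi,\psi)=\int_0^\infty\bigg(\int_\R\frac{|\tilde\psi|^2-|\psi|^2}{2\jo}\,ds-D_\omega\bigg)d\omega .
\end{equation}
For a constant of modulus $r>0$, its Euler--Lagrange equation is \eqref{scalar}.

\subsection{Minimizers are constant}

\begin{lemma}\label{liouvillelemma}
The integral \eqref{Edef} converges absolutely. If $\psi\in\mathcal C$ and $\mathcal E(\psi+\beta,\psi)\ge0$ for all $\beta\in C_c^\infty(\R)$, then $\psi$ is a constant of modulus one.
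\end{lemma}
\begin{proof}
Define
$$e_\omega(s)=\jo+\frac{|\psi(s)|^2-1}{2\jo}-\frac{d}{ds}\ln|y^-(s)| .$$
The derivative is a Rayleigh quotient of the Hermitian matrix $X$. Hence
\begin{equation}\label{twoineq}
\frac d{ds}\ln|y^-|\le\sqrt{\omega^2+|\psi|^2}\le\jo+\frac{|\psi|^2-1}{2\jo},
\end{equation}
that is, $e_\omega\ge0$. If $e_\omega$ vanishes identically, then $|\psi|=1$ and $y^-(s)$ is an eigenvector of $X(s)$ for every $s$. Its slope $-i\psi/(\omega+\jo)$ is then constant, and so is $\psi$. Conversely, if $\psi$ is a constant of modulus one, then $e_\omega=0$ and $\Theta(y^+,y^-)=0$.

For $\omega\ge2$, equation \eqref{riccati} and the modulus of continuity of $\psi$ give
$$u(s)=-i\int_0^\infty e^{-2\omega s'}\psi(s-s')\,ds'+O(\omega^{-3})=-\frac{i\psi(s)}{2\omega}+O\Big(\frac1{\omega\ln\omega}\Big).$$
So the angle between $y^-$ and the top eigenvector of $X$ is $O(1/(\omega\ln\omega))$. The defect in the second inequality of \eqref{twoineq} is $O(\omega^{-3})$. Consequently,
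\begin{equation}\label{ebound}
0\le e_\omega(s)\le\frac{C}{(1+\omega)\ln^2(2+\omega)}\qquad\text{for all }\omega>0 .
\end{equation}
Evaluating the determinants in \eqref{Ddef} at $s=b$, we find
\begin{equation}\label{Eformula}
\mathcal E(\tilde\psi,\psi)=\int_0^\infty\bigg(\int_a^b(\tilde e_\omega-e_\omega)\,ds+\Theta(\tilde y^+,\tilde y^-)(b)-\Theta(y^+,y^-)(b)\bigg)d\omega .
\end{equation}
This converges absolutely by \eqref{Theta} and \eqref{ebound}. By mollification and dominated convergence, the hypothesis extends to all compactly supported $\beta\in\mathcal C$.

Let $c_\pm$ be constants of modulus one, and let $T=b-a-2\ge4$. On $[a+1,b-1]$, take for $\tilde\psi$ a plane wave $c_-e^{i\alpha(s-a-1)}$ that ends at $c_+$, with $|\alpha|\le\pi/T$. On the two remaining unit intervals, take convex combinations of $\psi$ and $c_\pm$ with affine weights, so that $\tilde\psi\in\mathcal C$ with constants independent of $a$ and $b$.

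Let $y^0$ be the solution $y^+$ for this plane wave, extended to all of $\R$. Conjugation with $e^{i\alpha s\sigma_3/2}$ shows that $|y^0|$ decays at the constant rate
$$\re\sqrt{1+(\omega+i\alpha/2)^2}=\jo+O(\alpha^2\jo^{-3}).$$
Since $\det(y^0,\tilde y^-)$ is constant on $[a+1,b-1]$ and $\Theta\ge0$, it follows that
$$\int_{a+1}^{b-1}\tilde e_\omega\,ds\le\frac{C}{T\jo^3}+\Theta(y^0,\tilde y^-)(a+1).$$
Inserting this in \eqref{Eformula} and using $\mathcal E\ge0$, we obtain
\begin{align}\nonumber
\int_0^\infty\!\!\int_a^be_\omega\,ds\,d\omega\le\frac CT+\int_0^\infty\bigg(&\int_a^{a+1}\tilde e_\omega\,ds+\int_{b-1}^b\tilde e_\omega\,ds\\ \label{competitor}
&+\Theta(y^0,\tilde y^-)(a+1)+\Theta(\tilde y^+,\tilde y^-)(b)\bigg)d\omega .
\end{align}
The right-hand side is bounded uniformly in $a$ and $b$, so $\iint e_\omega\,ds\,d\omega<\infty$.

Choose sequences $a\to-\infty$ and $b\to\infty$ along which $\psi(a+\cdot)$ and $\psi(b+\cdot)$ converge locally uniformly. By Fatou's lemma, the limits have $e_\omega\equiv0$, so they are constants of modulus one. We use them as $c_\mp$. Then $\tilde\psi(a+\cdot)\to c_-$ and $\tilde\psi(b+\cdot)\to c_+$ locally uniformly, so the right-hand side of \eqref{competitor} tends to zero by dominated convergence. Thus $e_\omega\equiv0$ for $\psi$ itself.
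\end{proof}

\subsection{The linearized equation}
Let $\psi$ be a constant of modulus one, and put
$$Q_\omega(\zeta,\beta)=\iint\re\tr\big([\zeta(s)]\,\mathcal G_\omega(s,s')\,[\beta(s')]\,\mathcal G_\omega(s',s)\big)\,ds\,ds'.$$
Write $\zeta=\psi(\zeta_1+i\zeta_2)$ and $\beta=\psi(\beta_1+i\beta_2)$ with real $\zeta_j,\beta_j$. Conjugation with a diagonal unitary matrix reduces the computation to $\psi=1$, and \eqref{Gconst} gives
\begin{equation}\label{Qformula}
Q_\omega(\zeta,\beta)=-\iint e^{-2\jo|s-s'|}\Big(\frac{\omega^2}{\jo^2}\zeta_1(s)\beta_1(s')+\zeta_2(s)\beta_2(s')\Big)ds\,ds' .
\end{equation}

\begin{lemma}\label{jacobilemma}
Let $\beta$ be continuous with $|\beta(s)|\le Ce^{|s|/2}$. Suppose that
\begin{equation}\label{jacobi}
\lim_{R\to\infty}\bigg(\re\int_\R\overline{\mathsf M_R\zeta}\,\beta\,ds+\int_0^RQ_\omega(\zeta,\beta)\,d\omega\bigg)=0\qquad\text{for all }\zeta\in C_c^\infty(\R).
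\end{equation}
Then $\beta(s)=i\psi(b_0+b_1s)$ with $b_0,b_1\in\R$.
\end{lemma}
\begin{proof}
The Fourier transform of $e^{-2\jo|s|}$ is $\jo/(\jo^2+p^2/4)$, and $\frac12\ln(4R^2+p^2)-\int_0^R\jo^{-1}d\omega\to0$. By \eqref{Qformula}, the multipliers acting on $\zeta_1$ and $\zeta_2$ in \eqref{jacobi} therefore converge, with polynomial bounds on the strip $|\im p|\le1$, to
$$\Big(1+\frac{p^2}4\Big)J(p)\quad\text{and}\quad\frac{p^2}4J(p),\qquad\text{where } J(p)=\int_0^\infty\frac{d\omega}{\jo(\jo^2+p^2/4)} .$$
By density, the resulting equations hold for test functions whose derivatives of all orders are $O(e^{-|s|})$. On the strip, $J$ is analytic and $\re J\ge c(1+|p|)^{-4}$. Hence the multipliers $1/J$ and $1/((1+p^2/4)J)$ map $C_c^\infty$ into this class of test functions. It follows that $\beta_1=0$ and $\beta_2''=0$ as distributions.
\end{proof}

\section{Asymptotics for the minimizers}\label{localsec}

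\subsection{Convergence to the Dirac operator}
Let $\eta_x$ be the row vector $(e^{ikx},e^{-ikx})$. In both models,
$$W_x:=\sum_{y,y'}\eta_y^*\,V_x(y,y')\,\eta_{y'}=g_0+[ge^{-2ikx}],$$
where $g_0=1$ (Holstein) or $g_0=-2\cos k$ (SSH). Therefore
\begin{equation}\label{averaging}
\eta_x^*\eta_x=1+\cdots,\qquad\beta^\sharp_xW_x=[\beta(s_x)]+\cdots,
\end{equation}
where the omitted terms contain a factor $e^{\pm2ikx}$ or $e^{\pm4ikx}$. Since $4k_\infty\notin2\pi\Z$, such terms disappear in the limit of Riemann sums in $s_x$.

\begin{lemma}\label{convlemma}
Suppose that $\|\varphi\|_\infty=O(\Delta)$ and that $\varphi/\Delta$ has profile $\psi\in\mathcal C$.

$(a)$ Let $u$ be uniformly bounded solutions of $H_\varphi u=\Delta zu$ on $\Z$, with $z\to z_\infty$. Along a subsequence, $u_x=\eta_xY(s_x)+o(1)$ for bounded $s_x$, where $Y$ is bounded and $\mathcal D_\psi Y=z_\infty Y$.

$(b)$ For fixed $\omega>0$, uniformly for bounded $s_x$ and $s_y$,
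$$G_{\Delta\omega}(x,y)=v^{-1}\eta_x\,\mathcal G_\omega(s_x,s_y)\,\eta_y^*+o(1).$$
\end{lemma}
\begin{proof}
Given $u$, define $Y_x\in\C^2$ by $u_x=\eta_xY_x$ and $u_{x+1}=\eta_{x+1}Y_x$. A computation gives
\begin{equation}\label{prufer}
Y_x-Y_{x-1}=\frac iv\,\sigma_3\eta_x^*\big((K+2\cos k)u\big)_x .
\end{equation}
In case $(a)$ we have $(K+2\cos k)u=\Delta zu-V(\varphi)u=O(\Delta)$. Thus $Y$ is bounded and Lipschitz as a function of $s_x$, and it converges along a subsequence. Summing \eqref{prufer} and using \eqref{averaging}, we find that the limit solves $Y'=i\sigma_3(z_\infty-[\psi])Y$.

For $(b)$, take $u=G_{\Delta\omega}(\cdot,y)$, which is bounded by Lemma \ref{Glemma}. We may assume that $s_y$ and $\eta_y$ converge. The same argument applies, except that $Y$ has an extra jump $iv^{-1}\sigma_3\eta_y^*$ at $y$. The uniqueness of $\mathcal G_\omega$ identifies the limit. For $x=y$, either one-sided value of $\mathcal G_\omega$ may be used, since $\eta_y\sigma_3\eta_y^*=0$.
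\end{proof}

We record two consequences of $(b)$ and \eqref{averaging}. For continuous $\beta$ with compact support,
\begin{equation}\label{onepoint}
\Delta\tr\big(G_{\Delta\omega}V(\beta^\sharp)\big)\to\int_\R\tr\big(\mathcal G_\omega(s,s)[\beta(s)]\big)ds .
\end{equation}
(In the SSH model, the jump of $\mathcal G_\omega$ adds a constant to $\tr V_xG_{\Delta\omega}$, which averages out against $\beta^\sharp$.) Next, let $G$ and $G'$ belong to two distortions with the same constant profile $\psi$, $|\psi|=1$. Let $w,w'$ have profiles $\beta,\beta'$, and cut off $w,w',\beta,\beta'$ to fixed bounded intervals in $s$. Then
\begin{equation}\label{twopoint}
\Delta^2\re\tr\big(V(w)G'_{\Delta\omega}V(w')G_{\Delta\omega}\big)\to Q_\omega(\beta,\beta').
\end{equation}

\subsection{Minimizers are locally cosines}
We call a sequence of periodic distortions $\varphi$ a \emph{local cosine} if, for every choice of base points $y$, each subsequence has a further subsequence along which $\varphi_{y+\cdot}/\Delta$ has a constant profile of modulus one. This implies $\|\varphi\|_\infty\le3\Delta$.

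\begin{lemma}\label{cosinelemma}
Every sequence of minimizers is a local cosine.
\end{lemma}
\begin{proof}
By translation invariance and Lemmas \ref{apriorilemma} and \ref{liouvillelemma}, it suffices to prove $\mathcal E(\psi+\beta,\psi)\ge0$ when $\psi$ is a profile of $\varphi/\Delta$ and $\beta\in C_c^\infty(\R)$. Let $w=\Delta\beta^\sharp$, so that $\|w\|_1=O(1)$ and $\sum_xw_x=o(1)$. Put
$$d_\omega=\ln|\det(1+G_\omega V(w))|=\int_0^1\re\tr\big(G_\omega^{\varphi+\tau w}V(w)\big)d\tau .$$
The identity $|e|-|e'|=\frac2\pi\int_0^\infty\ln\big|\frac{e-i\omega}{e'-i\omega}\big|\,d\omega$ gives
\begin{equation}\label{Omegadiff}
0\le\Omega(\varphi+w)-\Omega(\varphi)=\frac{\langle w,\varphi+w/2\rangle}{\lambda'}-\frac1\pi\int_0^\infty\big(d_\omega-\re\tr G^\Z_\omega V(w)\big)d\omega .
\end{equation}
We split the integral at $R\Delta$, where $R$ is large and fixed.

By Lemma \ref{Glemma}$(a)$ and \eqref{finitesize}, the first term and the upper part together equal
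$$\langle\mathcal L_{R\Delta}w,\varphi+w/2\rangle+O(\Delta/R)+o(\Delta).$$
By Lemma \ref{Llemma}$(c)$ and the relation $2\pi\nu v=|g|^2$,
$$\frac\pi\Delta\langle\mathcal L_{R\Delta}w,\varphi+w/2\rangle\to\re\int_\R\overline{\mathsf M_R\beta}\,(\psi+\beta/2)\,ds .$$

In the lower part, $\tr G^\Z_\omega V(w)=o(1)$ uniformly, and $d_{\Delta\omega}\to D_\omega$ by \eqref{onepoint} and \eqref{Ddef}. We need a majorant. For $\Delta\le\omega\le R\Delta$, Lemma \ref{Glemma} gives $|d_\omega|\le C$. For smaller $\omega$, write
$$d_\omega=\int_\R\xi(e)\frac{e}{e^2+\omega^2}\,de,$$
where $\xi$ is the difference of the eigenvalue counting functions of $H_\varphi$ and $H_{\varphi+w}$. By the rank of $V(w)$, we have $|\xi|\le C/\Delta$.

We claim that $|\xi(e)|\le C$ for $|e|\le c$. Cutting two bonds isolates an interval of length $O(1/\Delta)$ that contains the perturbation, and it changes $\xi$ by a bounded amount. On this interval, both operators are within $O(\Delta)$ of the free Dirichlet operator, whose eigenvalues near zero are at least $c\Delta$ apart. This proves the claim. Hence $|\partial_\omega d_\omega|\le C/\omega$ for $\omega\le\Delta$, and so $|d_{\Delta\omega}|\le C\ln(2+1/\omega)$ for $0<\omega\le R$.

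Multiplying \eqref{Omegadiff} by $\pi/\Delta$ and passing to the limit, we obtain
$$0\le\re\int_\R\overline{\mathsf M_R\beta}\,(\psi+\beta/2)\,ds-\int_0^RD_\omega\,d\omega+O(1/R).$$
As $R\to\infty$, $\mathsf M_R\beta-\beta\int_0^R\jo^{-1}d\omega\to0$ in $L^1$. The right-hand side thus tends to $\mathcal E(\psi+\beta,\psi)$.
\end{proof}

\subsection{The gap and the particle number}
For a local cosine, $|a[\varphi]_x|=(1+o(1))\Delta/|g|$. We define its \emph{phase} $\theta_x$, up to a global multiple of $2\pi$, by
$$a[\varphi]_x=|a[\varphi]_x|\,e^{i\theta_x},\qquad\theta_{x+1}-\theta_x=2k+o(1).$$
Then $\theta_{x+L}=\theta_x+2\pi n$ for an integer $n$, which we call the \emph{winding number}. For $j=O(1/\Delta)$ we have $\theta_{x+j}-\theta_x=2kj+o(1)$. Averaging over $x$ with $j=\lfloor1/\Delta\rfloor$ gives
\begin{equation}\label{winding}
\pi n/L=k+o(\Delta).
\end{equation}

\begin{lemma}\label{gaplemma}
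Let $\varphi$ be a local cosine. Then the eigenvalues of $H_\varphi$ have modulus at least $(1-o(1))\Delta$, there are eigenvalues at $\pm(1+o(1))\Delta$, and exactly $n$ eigenvalues are negative. Moreover,
\begin{equation}\label{Ggapped}
|G_\omega(x,y)|\le C(1+\omega)^{-1}e^{-c(\tilde\omega+\Delta)d(x,y)}\qquad\text{for all }\omega\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Regard $H_\varphi$ as a periodic operator on $\Z$; its spectrum contains that on the ring. Suppose that $\Delta z$ lies in the spectrum and $z\to z_\infty\in(-1,1)$. Normalize and translate a Bloch solution so that $|u_0|=\|u\|_\infty=1$. By Lemma \ref{convlemma}$(a)$, the equation $\mathcal D_\psi Y=z_\infty Y$ then has a nonzero bounded solution for a constant $\psi$ of modulus one. This is impossible, since the characteristic exponents are $\pm\sqrt{1-z_\infty^2}$. This proves the first assertion, and \eqref{Ggapped} follows from Lemma \ref{Glemma}. Note that the argument for the first assertion works for any positive sequence $\Delta\to0$ and any periods $L$.

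By Lemma \ref{convlemma}$(b)$ and \eqref{Gconst}, the Herglotz functions
$$\Delta\sum_{0\le s_x\le1}(H_\varphi-\Delta z)^{-1}(x,x)$$
on the ring converge on the positive imaginary axis to $z/\sqrt{1-z^2}$. Their measures therefore converge vaguely to a measure with support $\{|z|\ge1\}$. This proves the second assertion.

For the third, recall that when zero lies in a gap of the operator on $\Z$, the number of negative eigenvalues on the ring is $L$ times the integrated density of states at zero. It is constant under deformations that keep this gap open. Put $k'=\pi n/L$ and consider, for $0\le\tau\le1$, the periodic distortions
$$2\,|a[\varphi]_x|^{1-\tau}(\Delta/|g|)^\tau\cos\big((1-\tau)\theta_x+2\tau k'x\big).$$
By \eqref{winding} they are local cosines, so the gap stays open. At $\tau=1$ we may also move $k$ to $k'$, since $k'-k=o(\Delta)$. Finally, we decrease the amplitude of the pure cosine to zero. The gap stays open at every positive amplitude, by the first assertion applied with $k'$ and a smaller $\Delta$. As the amplitude tends to zero, the integrated density of states tends to the free value $k'/\pi=n/L$.
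\end{proof}

\section{Ordering of the minimizers}\label{ordersec}

\subsection{The difference of two minimizers}
Let $\varphi\ne\varphi'$ be minimizers for the same parameters, and put $w=\varphi'-\varphi$. Fix $\epsilon\in(0,1/2]$ small compared with the decay rates in Lemmas \ref{Glemma}$(a)$, \ref{chilemma}, and \ref{Llemma}, and in \eqref{finitesize} and \eqref{Ggapped}. We measure the size of $w$ near $y$ by
$$\|w\|_y=\max_{x\in\Z}|w_x|\,e^{-\epsilon|s_x-s_y|}>0 .$$

\begin{lemma}\label{differencelemma}
Suppose that $\varphi/\Delta$ and $\varphi'/\Delta$ have the same profile $\psi$. Then $\|w\|_0=o(\Delta)$, and along a subsequence $w/\|w\|_0$ has profile $i\psi(b_0+b_1s)$, where $b_0,b_1$ are real and not both zero.
\end{lemma}
\begin{proof}
We first allow the constant profiles $\psi$ and $\psi'$ of $\varphi/\Delta$ and $\varphi'/\Delta$ to differ. Put $\hat w=w/\|w\|_0$. The difference of the two gap equations \eqref{gapeq} is
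$$\frac{\hat w_x}{\lambda'}=-\frac1\pi\int_0^\infty\re\tr\big(V_xG'_\omega V(\hat w)G_\omega\big)d\omega .$$
For $\omega\ge R\Delta$, replace $G_\omega$ and $G'_\omega$ by $G^0_\omega$. By Lemma \ref{Glemma}$(a)$, this changes the integrand by $O(\Delta\omega^{-2}e^{\epsilon|s_x|})$. Using also \eqref{finitesize}, we get
\begin{equation}\label{weq}
(\mathcal L_{R\Delta}\hat w)_x+\frac1\pi\int_0^{R\Delta}\re\tr\big(V_xG'_\omega V(\hat w)G_\omega\big)d\omega=\big(O(R^{-1})+o(1)\big)e^{\epsilon|s_x|}.
\end{equation}
By \eqref{Ggapped}, the integral is $O(Re^{\epsilon|s_x|})$. So by Lemma \ref{Llemma}$(b)$, $\hat w$ has a profile $\beta$ along a subsequence. Passing to a further subsequence, we are in one of two cases.

If $\|w\|_0/\Delta$ has a positive limit, then $\beta$ is a multiple of the constant $\psi'-\psi$.

If $\|w\|_0=o(\Delta)$, then $\psi'=\psi$. Multiply \eqref{weq} by $\pi\Delta\zeta^\sharp_x$ with $\zeta\in C_c^\infty(\R)$, and sum over $x$. By Lemma \ref{Llemma}$(c)$ and \eqref{twopoint}, with the tails controlled by \eqref{Ggapped}, the expression in parentheses in \eqref{jacobi} is $O(1/R)$. Lemma \ref{jacobilemma} gives $\beta=i\psi(b_0+b_1s)$.

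In both cases $\beta$ is affine, and the same is true at any other base point. We now show that $\beta\not\equiv0$. Let the maximum defining $\|w\|_0$ be attained at $y$. It suffices to show that $s_y$ stays bounded. Suppose that $s_y\to+\infty$; the case $s_y\to-\infty$ is symmetric. We have
$$|w_x|\le|w_y|\,e^{\epsilon(|s_x|-s_y)}\qquad\text{for all }x,$$
so $\|w\|_y=|w_y|$. With $y$ as base point, we therefore obtain an affine profile that is nonzero at $s=0$ and is $O(e^{\epsilon s})$ as $s\to-\infty$. This is impossible, so $\beta\not\equiv0$.

If $\psi=\psi'$, this rules out the first case, and the lemma follows.
\end{proof}

\subsection{The non-crossing lemma}
Let $\delta_x=\theta'_x-\theta_x$ be the difference of the phases of $\varphi'$ and $\varphi$. We call $x$ a \emph{crossing} if the closed interval with endpoints $\delta_x$ and $\delta_{x+1}$ meets $2\pi\Z$.

Since $a[\varphi']/a[\varphi]=1+w^\flat/\varphi^\flat$, in the situation of Lemma \ref{differencelemma} there is an integer $l$ such that
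\begin{equation}\label{delta}
\delta_x=2\pi l+\frac{\|w\|_0}{\Delta}\big(b_0+b_1s_x+o(1)\big)\qquad\text{for bounded }s_x .
\end{equation}
If $0$ is a crossing, the two profiles agree, because $\delta_1-\delta_0=o(1)$. So \eqref{delta} applies, and necessarily
\begin{equation}\label{transversal}
b_0=0,\qquad b_1\ne0 .
\end{equation}

\begin{lemma}\label{crossinglemma}
Any two crossings $x_1,x_2$ satisfy $\Delta\,d(x_1,x_2)\to0$.
\end{lemma}
\begin{proof}
Suppose not. By \eqref{delta} and \eqref{transversal}, $\Delta\,d(x_1,x_2)$ has no finite positive limit point, so we may assume that it tends to infinity. Cut the ring after $x_1$ and after $x_2$ into two arcs $A$ and $B$, and put
$$\varphi^A=\varphi+w1_A,\qquad\varphi^B=\varphi+w1_B,\qquad \varrho^2=\|w\|_{x_1}^2+\|w\|_{x_2}^2 .$$
By Lemma \ref{differencelemma}, $\varrho=o(\Delta)$. Hence $\varphi^A$ and $\varphi^B$ are local cosines, with the same profiles as $\varphi$ at $x_1$ and $x_2$. In particular, their Green functions $G^A_\omega$ and $G^B_\omega$ satisfy \eqref{Ggapped}.

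Let $Z_\omega=G^A_\omega V(w1_A)G^B_\omega V(w1_B)$. Direct multiplication shows that
$$(H_{\varphi^A}-i\omega)(1-Z_\omega)=(H_{\varphi'}-i\omega)\,G_\omega^B\,(H_\varphi-i\omega).$$
Taking determinants, and noting that the terms of $\Omega$ that are sums over sites cancel, we obtain
\begin{equation}\label{swap}
\Omega(\varphi^A)+\Omega(\varphi^B)-\Omega(\varphi)-\Omega(\varphi')=\frac1\pi\int_0^\infty\ln|\det(1-Z_\omega)|\,d\omega .
\end{equation}

Each $V_x$ is a sum of at most two rank-one operators supported on $\{x,x+1\}$. Distributing factors $|w_x|^{1/2}$, we see that the nonzero eigenvalues of $Z_\omega$ are those of a product of two matrices whose squared Hilbert--Schmidt norms are at most
\begin{equation}\label{HS}
C\sum_{x\in A,\,y\in B}|w_x||w_y|\,\frac{e^{-c(\tilde\omega+\Delta)d(x,y)}}{(1+\omega)^2}\le\frac{C\varrho^2}{(\omega+\Delta)^2}=o(1).
\end{equation}
Here we used that a shortest path from $x$ to $y$ passes through a cut, so that $|w_x||w_y|\le\varrho^2e^{\epsilon\Delta d(x,y)/v}$. Consequently,
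$$\ln|\det(1-Z_\omega)|=-\re\tr Z_\omega+O\big(\varrho^4(\omega+\Delta)^{-4}\big).$$
The integral of the error term is $o(\varrho^2/\Delta)$.

At the base point $x_j$, the profile of $w/\|w\|_{x_j}$ is $i\psi_j\,b_{1,j}\,s$ with $b_{1,j}\ne0$, by \eqref{transversal}. By \eqref{Qformula}, the form $Q_\omega$, evaluated on the restrictions of this profile to the two half-lines, equals
$$-b_{1,j}^2\int_0^\infty\!\!\int_{-\infty}^0ss'\,e^{-2\jo(s-s')}\,ds'\,ds=\frac{b_{1,j}^2}{16\jo^4}.$$
We apply \eqref{twopoint} at each cut, using \eqref{HS} to control the tails and the $\omega$-integral. It follows that \eqref{swap} equals
$$-\frac1{\pi\Delta}\sum_{j=1}^2\|w\|_{x_j}^2\,b_{1,j}^2\int_0^\infty\frac{d\omega}{16\jo^4}+o(\varrho^2/\Delta)<0 .$$
Thus $\varphi^A$ or $\varphi^B$ has lower energy than the minimizers, which is a contradiction.
\end{proof}

\begin{lemma}\label{orderlemma}
The winding numbers $n,n'$ of two distinct minimizers differ by at most one. If $n=n'$, there are no crossings, and
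\begin{equation}\label{lipschitz}
|\varphi'_x-\varphi_x|\le(2+o(1))\,\Delta\,\dist(\delta_x,2\pi\Z)\qquad\text{for all }x .
\end{equation}
\end{lemma}
\begin{proof}
We have $\delta_{x+L}-\delta_x=2\pi(n'-n)$. By Lemma \ref{crossinglemma}, all crossings lie in one arc of length $o(1/\Delta)$, on which $\delta$ changes by $o(1)$. On the rest of the ring, $\delta$ stays between two consecutive multiples of $2\pi$. Hence $|n'-n|\le1$.

Let $n=n'$, so that $\delta$ is periodic. Suppose that $0$ is a crossing, and let $j=\lfloor1/\Delta\rfloor$. By \eqref{delta} and \eqref{transversal}, $\delta-2\pi l$ has opposite signs at $j$ and at $L-j$. So there is another crossing in $[j,L-j]$, which contradicts Lemma \ref{crossinglemma}.

It suffices to prove \eqref{lipschitz} at $x=0$, along a subsequence with profiles $\psi$ and $\psi'$. We have $|w_0|\le2|w^\flat_0|$, since $|g|\ge1$. If $\psi\ne\psi'$, the claim follows from $|\psi'-\psi|\le|\arg(\psi'/\psi)|$. If $\psi=\psi'$, the absence of crossings forces $b_1=0$ in \eqref{delta}, so $b_0\ne0$. Then both $|w^\flat_0|$ and $\Delta\dist(\delta_0,2\pi\Z)$ equal $\|w\|_0(|b_0|+o(1))$.
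\end{proof}

\subsection{Proof of Theorem \ref{periodth}}\label{periodproof}
It is enough to prove the assertions for late terms of an arbitrary sequence with $\lambda\to0$, with $\rho=N/L$ convergent in $I$, and with $L\Delta_0\to\infty$, where $\Delta_0=\Delta(\lambda,\pi\rho)$.

We first return to fixed particle number. For $|k-\pi\rho|\le\Delta_0$, we have $\Delta(\lambda,k)/\Delta_0\to1$, so \eqref{sequence} holds. Let $\mathcal N(k)$ be the set of integers $N'$ that minimize $\min E_{N'}-\mu(k)N'$. If $N'\in\mathcal N(k)$, every ground state with $N'$ levels gives a minimizer $\varphi$ of $\Omega$. By Lemma \ref{gaplemma}, its winding number is $N'$. Lemma \ref{orderlemma} therefore shows that $\mathcal N(k)$ has diameter at most one.

By \eqref{winding}, all elements of $\mathcal N(k)$ are less than $N$ at $k=\pi\rho-\Delta_0$ and greater than $N$ at $k=\pi\rho+\Delta_0$. In this interval, choose the smallest $k$ with $\max\mathcal N(k)\ge N$. Since $\mu(k)$ is continuous, this $k$ exists and satisfies $\min\mathcal N(k)\le N-1$. Hence
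\begin{equation}\label{Nk}
\mathcal N(k)=\{N-1,N\},\qquad k=\pi\rho+o(\Delta_0).
\end{equation}
In particular, $N+1\notin\mathcal N(k)$, which proves $(c)$.

Let $\phi=-\lambda c_k+t\varphi$ be a ground state. Then $\varphi$ and all its translates $\varphi_{j+\cdot}$ are minimizers with winding number $N$. The phase difference $\theta_{x+j}-\theta_x$ has mean $2\pi j\rho$ over the ring. If $\varphi_{j+\cdot}=\varphi$, this difference is a constant in $2\pi\Z$. Otherwise, by Lemma \ref{orderlemma}, it stays in one component of $\R\setminus2\pi\Z$, and so does its mean. Thus $\varphi_{j+\cdot}=\varphi$ if and only if $j\rho\in\Z$, which is $(a)$.

The same alternative gives
\begin{equation}\label{birkhoff}
\sgn(\theta_{x+j}-\theta_x-2\pi l)=\sgn(j\rho-l)\qquad\text{for all }x,j,l\in\Z .
\end{equation}
Hence $F(\rho x+l):=\theta_x+2\pi l$ and $f(\rho x+l):=\phi_x$ are well defined on $q^{-1}\Z$. The function $F$ is increasing, and $F(u+1)=F(u)+2\pi$. By \eqref{lipschitz} and $t\to1$,
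$$|f(u)-f(u')|\le(2+o(1))\,\Delta_0\,|F(u)-F(u')| .$$
So the variation of $f$ over a period is at most $(4\pi+o(1))\Delta_0<13\Delta_0$. Linear interpolation extends $f$ to $\R/\Z$, and $(b)$ follows. \qed

\subsection{Proof of Theorem \ref{gapth}}\label{gapproof}
Choose $k$ as in \eqref{Nk}. Then $K+V(\phi)-\mu=tH_\varphi$, where $\varphi$ is a minimizer with winding number $N$, and $t\to1$. The formula for the gap is Lemma \ref{gaplemma}. The local shape follows from Lemma \ref{cosinelemma}, because a constant profile of modulus one corresponds to $\varphi_x=2|g|^{-1}\Delta\cos(2kx+\vartheta)+o(\Delta)$, and $k=\pi\rho+o(\Delta)$. \qed

\subsection{Proof of Theorem \ref{irrationalth}}\label{irrationalproof}
We take $\lambda_0$ so small that, under the assumptions of Theorem \ref{periodth}, \eqref{birkhoff} holds, $|a[\varphi]_x|\ge\Delta/3$, and $|\theta_{x+1}-\theta_x-2k|\le1$.

Since $\rho$ is irrational, $f(\rho x):=\phi_x$ defines a function on a dense subset of $\R/\Z$. For any finite set of integers $x$, the points $Nx/L$ eventually have the same cyclic order as the points $\rho x$. By Theorem \ref{periodth}$(b)$, $f$ therefore has variation at most $13\Delta$ on this subset. Defining $f$ at the remaining points by right limits does not increase the variation.

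Pass to a subsequence along which $k$, $e_N$, $e_{N+1}$, and all the phases $\theta_x$ converge, where we normalize $\theta_0\in[0,2\pi)$. By \eqref{birkhoff}, the limiting phase satisfies $|\theta_x-\theta_0-2\pi\rho x|\le2\pi$. If $\phi$ had a period $j$, then $\theta_{x+j}-\theta_x$ would be a constant in $2\pi\Z$, and $\rho$ would be rational. So $\phi$ is not periodic.

Finally, identify each ring with an interval of $\Z$ centered at the origin. The ring operators then converge strongly to $K+V(\phi)$. Hence the limit of the intervals $(e_N,e_{N+1})$, which has length at least $\Delta$, contains no spectrum of $K+V(\phi)$. \qed

\begin{thebibliography}{99}

\bibitem{AAR1992} S. Aubry, G. Abramovici, and J.-L. Raimbault, Chaotic polaronic and bipolaronic states in the adiabatic Holstein model, \emph{J. Stat. Phys.} \textbf{67} (1992), 675--780.

\bibitem{AL1983} S. Aubry and P. Y. Le Daeron, The discrete Frenkel--Kontorova model and its extensions I, \emph{Physica D} \textbf{8} (1983), 381--422.

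\bibitem{BGM1998} G. Benfatto, G. Gentile, and V. Mastropietro, Peierls instability for the Holstein model with rational density, \emph{J. Stat. Phys.} \textbf{92} (1998), 1071--1113.

\bibitem{BDK1982} S. A. Brazovskii, I. E. Dzyaloshinskii, and I. M. Krichever, Discrete Peierls models with exact solutions, \emph{Sov. Phys. JETP} \textbf{56} (1982), 212--225.

\bibitem{CT1973} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} \textbf{34} (1973), 251--270.

\bibitem{F1954} H. Fr\"ohlich, On the theory of superconductivity: the one-dimensional case, \emph{Proc. Roy. Soc. London A} \textbf{223} (1954), 296--305.

\bibitem{GKS2023} D. Gontier, A. E. K. Kouand\'e, and \'E. S\'er\'e, Phase transition in the Peierls model for polyacetylene, \emph{Ann. Henri Poincar\'e} \textbf{24} (2023), 3945--3966.

\bibitem{GN1974} D. J. Gross and A. Neveu, Dynamical symmetry breaking in asymptotically free field theories, \emph{Phys. Rev. D} \textbf{10} (1974), 3235--3253.

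\bibitem{KL1987} T. Kennedy and E. H. Lieb, Proof of the Peierls instability in one dimension, \emph{Phys. Rev. Lett.} \textbf{59} (1987), 1309--1312.

\bibitem{LL2024} E. Langmann and J. Lenells, Universality of mean-field antiferromagnetic order in an anisotropic 3D Hubbard model at half-filling, arXiv:2403.14768.

\bibitem{LM1994} J. L. Lebowitz and N. Macris, Low-temperature phases of itinerant fermions interacting with classical phonons: the static Holstein model, \emph{J. Stat. Phys.} \textbf{76} (1994), 91--123.

\bibitem{LA1983} P. Y. Le Daeron and S. Aubry, Metal-insulator transition in the Peierls chain, \emph{J. Phys. C} \textbf{16} (1983), 4827--4838.

\bibitem{LRA1974} P. A. Lee, T. M. Rice, and P. W. Anderson, Conductivity from charge or spin density waves, \emph{Solid State Commun.} \textbf{14} (1974), 703--709.

\bibitem{LN1995} E. H. Lieb and B. Nachtergaele, Stability of the Peierls instability for ring-shaped molecules, \emph{Phys. Rev. B} \textbf{51} (1995), 4777--4791.

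\bibitem{M2002} V. Mastropietro, Incommensurate charge density waves in the adiabatic Hubbard--Holstein model, \emph{Phys. Rev. B} \textbf{65} (2002), 075113.

\bibitem{P1955} R. E. Peierls, \emph{Quantum Theory of Solids}, Clarendon Press, Oxford, 1955.

\end{thebibliography}
\end{document}
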